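\documentclass[12pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm,amscd}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title{On effective very ampleness in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a regular scheme of dimension $d$, projective over $\mathbf Z$ or over a ring of $p$-adic integers. Its fibers may be reducible and non-reduced. We prove that $2K_X+mL$ is very ample for every ample line bundle $L$, once $m$ exceeds an explicit bound depending only on $d$. If $L-K_X$ is nef, then $mL$ itself is very ample and has no higher cohomology for $m$ beyond such a bound. The main step is an effective substitute for Kodaira vanishing, obtained from the Frobenius--Witt differentials of the equations of $X$.
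\end{abstract}

On a smooth complex projective variety $X$ of dimension $d$, Demailly showed in \cite{De} that $2K_X+mL$ is very ample for every ample line bundle $L$, as soon as $m$ exceeds a bound depending only on $d$. Koll\'ar \cite{Ko} and Siu \cite{Siu} obtained other effective results of this kind; for Fujita's freeness conjecture, see the recent preprint \cite{OA}. The proofs of Demailly, Koll\'ar and Siu rest on vanishing theorems of Kodaira type, which fail in characteristic $p$ by \cite{Ra}. In that characteristic, Smith \cite{Sm} and Keeler \cite{Ke} treated line bundles that are ample and globally generated, Di Cerbo and Fanelli \cite{DF} treated surfaces, and Gu, Zhang and Zhang \cite{GZZ} showed that there is no bound for $K_X+mL$, even on surfaces. For regular schemes of mixed characteristic, Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek extended Smith's theorem in \cite[Theorem E]{BMP}, and they gave a criterion for global generation in terms of Seshadri constants. Both of their results ask more of $L$ than ampleness. To our knowledge, the existence of a bound for all ample line bundles, in every dimension, has remained open in mixed characteristic.

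We settle this problem in Theorem \ref{thmmain}. If $X$ is regular of dimension at most $d$ and projective over $\mathbf Z$ or over a ring of $p$-adic integers, then $2K_X+mL$ is very ample for $m\geq m_2(d)$. If $A$ is ample and $A-K_X$ is nef, for instance if $A=K_X$ or $A=-K_X$ is ample, then $mA$ is very ample for $m\geq m_0(d)$ and has no higher cohomology for $m\geq d^2m_0(d)$. The constants do not depend on the residue characteristics, on the ramification of the base or on the singularities of the fibers. They are explicit but very large, and we make no attempt to optimize them. The base may be any regular ring whose closed points have perfect residue fields of positive characteristic, and $X$ need not be flat over it. As an application, we show in Corollary \ref{corbdd} that the special fibers of regular models of Fano varieties of a given dimension, with $-K_X$ ample, form a bounded family over $\mathbf Z$.

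The proof has two parts. The first is Theorem \ref{thmvan}: if $H$ is very ample and the closed fibers have dimension at most $n$, then for $1\leq i\leq n$ we have
$$H^i(X,K_X+L)=0\quad\text{whenever}\quad L-(n-i)\bigl(K_X+(d+1)H\bigr)\ \text{is ample}.$$
The scheme $X$ has no Frobenius, and the Frobenius of a non-reduced fiber is not even injective on functions. We use instead the Frobenius of the ambient projective space modulo $p$, which splits. This replaces $X$ modulo $p$ by an infinitesimal neighborhood, whose layers are built from the conormal bundle. To control them, we need enough linear forms on the conormal bundle. The partial derivatives of the equations do not suffice at the singular points of a fiber. The missing forms come from the Frobenius--Witt differentials of Saito \cite{FW}, which extend the total $p$-differentials of \cite{DKRZ}. They include a derivative in the direction of $p$, and they detect regularity where ordinary derivatives detect smoothness.

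The second part removes the dependence on $H$. By a Seshadri criterion based on Bhatt's vanishing theorem, a multiple $H=tA$ is very ample for some $t$ inversely proportional to the smallest Seshadri constant of $A$. For this $H$, there is then a curve $C$ whose multiplicity at some point is comparable to its degree. Theorem \ref{thmvan} shows that a bounded multiple of $H$ embeds the closed fiber as a set-theoretic intersection of quadrics. In this embedding $C$ spans a linear space of bounded dimension, so it lies in a subvariety of bounded degree. Since that degree is at least $t$, we obtain a bound for $t$. The idea of starting from an unknown very ample multiple and using it to bound itself goes back to \cite{De}.

Section \ref{sV} contains the vanishing theorem. After passing to a local base in Section \ref{ssloc}, we study the conormal bundle in Section \ref{sscon} and construct resolutions of the bundles derived from it in Section \ref{ssfr}. The theorem is proved in Section \ref{ssvan}. Section \ref{sA} deals with very ampleness. We prove the Seshadri criterion in Section \ref{ssSes} and the statement on quadrics in Section \ref{ssquad}, and we combine them in Section \ref{ssadj}.

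\tableofcontents

\bigskip

Throughout, $R$ is a regular noetherian ring whose residue fields at maximal ideals are perfect of positive characteristic, $d\geq 1$ is an integer, and $X$ is a regular projective $R$-scheme of dimension at most $d$. We write line bundles additively. A line bundle is \emph{very ample} if it is the restriction of $\cO(1)$ for a closed $R$-immersion $X\to\mathbf P^N_R$. If $\cN$ is the conormal bundle of such an immersion, the canonical bundle $K=K_X$ is $\det\cN^\vee\otimes\cO(-N-1)$; it does not depend on the immersion. A \emph{curve} in $X$ is an integral closed subscheme of dimension $1$ of a closed fiber. A line bundle is \emph{nef} if its degree on every curve is non-negative. Ampleness can be tested on the closed fibers, so the sum of an ample and a nef line bundle is ample.

\section{Vanishing}\label{sV}

\subsection{Standard pairs}\label{ssloc}

\begin{df}\label{dfstd}
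We call the pair $(R,X)$ standard if it satisfies the following conditions:

{\rm (1)} $R$ is $k[[t_1,\ldots,t_\nu]]$ or $W(k)[[t_1,\ldots,t_\nu]]$, where $k$ is an algebraically closed field of characteristic $p>0$ and $\nu\geq0$.

{\rm (2)} $X$ is connected and non-empty. If $p\neq0$ in $R$, then $p$ is a non-zero divisor on $X$.

\noindent
For a standard pair, $Z=X\otimes_Rk$ denotes the closed fiber.
\end{df}

\begin{lm}\label{lmred}
There are standard pairs $(R_\alpha,X_\alpha)$ and morphisms $g_\alpha\colon X_\alpha\to X$ with the following properties.

{\rm 1.} We have $\dim X_\alpha\leq d$ and $g_\alpha^*K_X\simeq K_{X_\alpha}$. The closed fiber of $X_\alpha$ is a connected component of a geometric closed fiber of $X$.

{\rm 2.} A line bundle $L$ on $X$ is nef, ample or very ample if and only if every $g_\alpha^*L$ is so. We have $H^i(X,L)=0$ if and only if $H^i(X_\alpha,g_\alpha^*L)=0$ for every $\alpha$.
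\end{lm}

\begin{proof}
For each maximal ideal $\mathfrak m$ of $R$, let $R'$ be the completion of a strict henselization of $R_{\mathfrak m}$. It is regular and faithfully flat over $R_{\mathfrak m}$, and its residue field $k$ is algebraically closed. The closed points of $X'=X\otimes_RR'$ lie in the closed fiber, and the completed local rings there are the completed strict henselizations of local rings of $X$. Hence $X'$ is regular of dimension at most $d$.

We take for the $X_\alpha$ the connected components of the schemes $X'$. By Cohen's structure theorem, $R'$ is a quotient of a ring $W(k)[[t_1,\ldots,t_\nu]]$. We take this ring for $R_\alpha$ if $p\neq0$ on the integral scheme $X_\alpha$, and its reduction modulo $p$ otherwise. The kernels of these surjections of regular local rings are generated by regular sequences, so the change of base ring does not affect the canonical bundle. This proves 1.

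Nefness and ampleness can be tested on the geometric closed fibers. A line bundle $L$ is very ample if and only if it is globally generated and $X\to\mathbf P(H^0(X,L))$ is a closed immersion. This condition and the vanishing of cohomology can be tested after the flat base changes $R\to R'$, and on each connected component. This proves 2.
\end{proof}

\subsection{Conormal bundle}\label{sscon}

In Sections \ref{sscon} and \ref{ssfr}, the pair $(R,X)$ is standard. We fix a very ample line bundle $H$ and a closed immersion $X\subset\mathbf P^N_R$ with $H=\cO(1)|_X$. Let $\cN$ be the conormal bundle, let $c$ be its rank, and put $b=\dim R$. The local ring of $X$ at every closed point has dimension $N+b-c$. Thus
\begin{equation}\label{eqdim}
c-b=N-\dim X\geq N-d,\qquad \det\cN^\vee=K+(N+1)H.
\end{equation}
We write $F$ for the absolute Frobenius, and we put
$$B=K+(d+1)H,\qquad \cG=F^*(\cN|_Z).$$

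The next lemma expresses in coordinates the regularity criterion by Frobenius--Witt differentials \cite[Section 2]{FW}. We include the short proof.

\begin{lm}\label{lmFW}
There is a morphism of vector bundles on $Z$
$$w\colon\cG\to\cO_Z(-pH)^{N+1}\oplus\cO_Z^{\,b}$$
that is injective on the fiber at every closed point.
\end{lm}

\begin{proof}
We treat $R=W(k)[[t_1,\ldots,t_\nu]]$. For $R=k[[t_1,\ldots,t_\nu]]$, omit the operator $\delta$ and the parameter $p$ below, and read $a_j$ for the Teichm\"uller lift $[a_j]$.

Let $\varphi$ be the lift of Frobenius to $R[x_0,\ldots,x_N]$ with $\varphi(t_l)=t_l^p$ and $\varphi(x_j)=x_j^p$. Put $\delta(f)=(\varphi(f)-f^p)/p$ and
$$w(f)=\Bigl(\bigl((\partial f/\partial x_j)^p\bigr)_{0\leq j\leq N},\ \bigl((\partial f/\partial t_l)^p\bigr)_{1\leq l\leq\nu},\ \delta(f)\Bigr).$$
The element $\delta(f+g)-\delta(f)-\delta(g)$ is divisible by $fg$, and $\delta(hf)=\varphi(h)\delta(f)+f^p\delta(h)$. Hence, for $f,g$ in an ideal $\mathfrak b$ and for any $h$, we have
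\begin{equation}\label{eqplin}
w(f+g)\equiv w(f)+w(g),\qquad w(hf)\equiv h^pw(f)\pmod{\mathfrak b+(p)}.
\end{equation}
If $f$ is homogeneous of degree $a$ in the $x_j$, the first $N+1$ components of $w(f)$ are homogeneous of degree $pa-p$, and the other $b$ are homogeneous of degree $pa$. So (\ref{eqplin}), applied to the homogeneous ideal of $X$, defines a morphism as in the statement.

Let $z\in Z$ be a closed point, say $z=(1:a_1:\cdots:a_N)$. We discard the component $(\partial f/\partial x_0)^p$ and set $x_0=1$; this substitution commutes with the remaining components. Let $\mathfrak n\subset R[x_1,\ldots,x_N]$ be the maximal ideal of $z$. By (\ref{eqplin}), evaluation of $w$ at $z$ gives a Frobenius semilinear map $\mathfrak n/\mathfrak n^2\to k^{N+b}$. On the basis formed by the $x_j-[a_j]$, the $t_l$ and $p$, its matrix is triangular with $1$ on the diagonal, since $\delta(p)=1-p^{p-1}$. The map is therefore bijective. As $X$ is regular at $z$, the map $\cN\otimes k(z)\to\mathfrak n/\mathfrak n^2$ is injective. Hence $w$ is injective at $z$.
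\end{proof}

\begin{cor}\label{cornef}
{\rm 1.} For every closed point $z\in Z$, there are an integer $r\geq N-d$ with $0\leq r\leq c$ and a morphism
$$u\colon\cG\to\cO_Z(-pH)^r\oplus\cO_Z^{\,c-r}$$
that is an isomorphism at $z$.

{\rm 2.} The line bundle $B$ is nef.
\end{cor}

\begin{proof}
1. Choose $c$ components of $w$ that are independent at $z$. At most $b$ of them take values in $\cO_Z^{\,b}$, so $r\geq c-b\geq N-d$ by (\ref{eqdim}).

2. By (\ref{eqdim}), $\det u$ is a section on $Z$ of
$$p\bigl(K+(N+1-r)H\bigr)=pB-p(r-N+d)H,$$
and it does not vanish at $z$. Since $r-N+d\geq0$, the restriction of $pB$ to $Z$ is globally generated.
\end{proof}

\subsection{Framed bundles}\label{ssfr}

We call a vector bundle on $Z$ \emph{elementary} if it is a finite direct sum of line bundles $\cO_Z(aH)$ with $a\geq0$.

\begin{df}\label{dffr}
Let $D$ be a line bundle on $Z$. A vector bundle $\cM$ on $Z$ is $D$-framed if, for every closed point $z\in Z$, there are a section $\sigma$ of $D$ not vanishing at $z$, an elementary bundle $\Phi$, and morphisms
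$$\iota\colon\cM\to\Phi(D),\qquad\pi\colon\Phi\to\cM$$
whose composition $\cM\to\cM(D)$ is multiplication by $\sigma$.
\end{df}

\begin{lm}\label{lmfr}
Let $\cM$ be a $D$-framed bundle.

{\rm 1.} There is an exact sequence $0\to\cM'(-D)\to\Phi\to\cM\to0$ of vector bundles, with $\Phi$ elementary and $\cM'$ again $D$-framed.

{\rm 2.} Let $\mathcal F$ be a coherent sheaf on $Z$ and let $i\geq0$. If $H^{i+j}(Z,\mathcal F(aH-jD))=0$ for all $a\geq0$ and $j\geq0$, then $H^i(Z,\cM\otimes\mathcal F)=0$.
\end{lm}

\begin{proof}
1. Choose finitely many data $(\sigma_j,\Phi_j,\iota_j,\pi_j)$ as in Definition \ref{dffr} such that the $\sigma_j$ have no common zero. Put $\Phi=\bigoplus\Phi_j$ and $\pi=\sum\pi_j\colon\Phi\to\cM$. Then $\pi$ is surjective, and its kernel $\mathcal K$ is a vector bundle. Put $\cM'=\mathcal K(D)$. The morphism
$$\theta_j=\sigma_j-\iota_j\pi\colon\Phi\to\Phi(D)$$
satisfies $\pi\theta_j=0$, so it takes values in $\cM'$. On $\mathcal K$, it is multiplication by $\sigma_j$. Hence the inclusion $\cM'\to\Phi(D)$ and the morphisms $\theta_j\colon\Phi\to\cM'$ show that $\cM'$ is $D$-framed.

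2. We use descending induction on $i$, the case $i>\dim Z$ being trivial. The sequence in 1 stays exact after tensoring with $\mathcal F$. Since $H^i(Z,\Phi\otimes\mathcal F)=0$, the group $H^i(Z,\cM\otimes\mathcal F)$ embeds in $H^{i+1}(Z,\cM'\otimes\mathcal F(-D))$. The latter vanishes by the induction hypothesis.
\end{proof}

Let $\mathcal E$ be a vector bundle of rank $c$ on an $\mathbf F_p$-scheme, and let $q$ be a power of $p$. We write $T_q(\mathcal E)$ for the quotient of the symmetric algebra of $\mathcal E$ by the ideal generated by the $q$-th powers of the local sections of $\mathcal E$. It is a graded vector bundle. A local basis is given by the monomials with all exponents less than $q$ in a local basis of $\mathcal E$.

\begin{lm}\label{lmT}
The component of degree $c(q-1)$ of $T_q(\mathcal E)$ is $(\det\mathcal E)^{\otimes(q-1)}$. Multiplication followed by projection to this component is a perfect pairing $\langle\ ,\ \rangle$ on $T_q(\mathcal E)$. If $u\colon\mathcal E\to\mathcal E'$ is a morphism of bundles of rank $c$, then
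$$\langle T_q(u)\xi,T_q(u)\eta\rangle=(\det u)^{q-1}\langle\xi,\eta\rangle.$$
\end{lm}

\begin{proof}
In a local basis $e_1,\ldots,e_c$, this component is spanned by $(e_1\cdots e_c)^{q-1}$. A $c\times c$ matrix acts on it through a multiplicative polynomial function of its entries, defined over $\mathbf F_p$ and homogeneous of degree $c(q-1)$. On $GL_c$ this function is a character, so it equals $\det^{q-1}$. This gives the first and the last assertion. The pairing is perfect because the monomials $\prod e_j^{a_j}$ and $\prod e_j^{q-1-a_j}$ form dual bases.
\end{proof}

\begin{pr}\label{prfr}
For every power $q>1$ of $p$, the bundle $\cM_q=T_{q/p}(\cG)^\vee$ is $qB$-framed.
\end{pr}

\begin{proof}
Let $z\in Z$ be a closed point, and let $u\colon\cG\to\mathcal E$ and $r$ be as in Corollary \ref{cornef}.1. Put $D_0=K+(N+1-r)H$, so that $\det u$ is a section of $pD_0$ on $Z$. The bundle $\Phi=T_{q/p}(\mathcal E)^\vee$ is elementary. Let $\pi\colon\Phi\to\cM_q$ be the transpose of $T_{q/p}(u)$.

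Through the pairings of Lemma \ref{lmT}, the morphism $T_{q/p}(u)$ becomes a morphism $\iota_0\colon\cM_q\to\Phi((q-p)D_0)$, and $\pi\iota_0=(\det u)^{q/p-1}$. Let $h$ be a section of $H$ not vanishing at $z$. Then $\det u\cdot h^{q(r-N+d)}$ is a section of $qB-(q-p)D_0$ not vanishing at $z$. Multiplying $\iota_0$ by it gives the required morphism $\iota$.
\end{proof}

\subsection{Effective vanishing}\label{ssvan}

We use a Frobenius splitting in the manner of Mehta and Ramanathan \cite{MR}. Here only the ambient space is split, so a thickening of the subscheme appears. For related uses of Frobenius pull-backs and of thickenings in vanishing theorems, see \cite{Ar} and \cite{BBLSZ}.

\begin{lm}\label{lmthick}
In the situation of Section {\rm \ref{sscon}}, put $X_1=X\otimes_RR/pR$ and $\cN_1=\cN|_{X_1}$. Let $L$ be a line bundle on $X$ and let $q>1$ be a power of $p$. Define vector bundles on $X_1$ by
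\begin{align*}
\mathcal W&=T_p(\cN_1)\otimes\cO_{X_1}\bigl(pK+(p-1)(N+1)H\bigr),\\
\cV_q&=T_{q/p}(F^*\cN_1)^\vee\otimes\mathcal W\otimes\cO_{X_1}(qL).
\end{align*}
If $H^j(X_1,\cV_q)=0$, then $H^j(X_1,K+L)=0$.
\end{lm}

Note that $\mathcal W$ does not depend on $q$.

\begin{proof}
Put $R_1=R/pR$ and $P=\mathbf P^N_{R_1}$, and let $F_q\colon P\to P$ be the $q$-th power Frobenius. The ring $R_1[x_0,\ldots,x_N]$ is free over its subring of $q$-th powers, with basis the monomials in the $t_l$ and $x_j$ with all exponents less than $q$. Hence the basis element $(x_0\cdots x_N)^{q-1}$ defines a split injection $\cO_P\to F_{q*}\cO_P((q-1)(N+1))$. Regard $\mathcal F=\cO_{X_1}(K+L)$ as a sheaf on $P$. By the projection formula, $H^j(P,\mathcal F)$ is a direct summand of $H^j(P,\mathcal F')$, where
$$\mathcal F'=F_q^*\mathcal F\otimes\cO_P((q-1)(N+1)).$$
It suffices to find a finite filtration on $\mathcal F'$ whose associated graded sheaf is $\cV_q$.

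By Definition \ref{dfstd}, $X_1\to P$ is a regular immersion with conormal bundle $\cN_1$. Let $J$ be its ideal, and let $J^{[q]}$ be the ideal generated by the $q$-th powers of the sections of $J$. Then $F_q^*\mathcal F$ is a line bundle on the subscheme $V(J^{[q]})$, and its restriction to $X_1$ is $q(K+L)$.

Suppose that an ideal $I\subset\cO_P$ is locally generated by a regular sequence $f_1,\ldots,f_c$, and let $q'$ be a power of $p$. The initial forms of the $f_j^{q'}$ form a regular sequence in ${\rm gr}_I\cO_P={\rm Sym}(I/I^2)$. Therefore ${\rm gr}_I(\cO_P/I^{[q']})=T_{q'}(I/I^2)$. We apply this first with $I=J^{[p]}$ and $q'=q/p$. The graded pieces are vector bundles on $V(J^{[p]})$, and we filter them further using $I=J$ and $q'=p$. The conormal bundle of $V(J^{[p]})$ restricts to $F^*\cN_1$ on $X_1$. So $\mathcal F'$ has a finite filtration with associated graded sheaf
$$T_{q/p}(F^*\cN_1)\otimes T_p(\cN_1)\otimes\cO_{X_1}\bigl(qK+qL+(q-1)(N+1)H\bigr).$$
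By Lemma \ref{lmT} and (\ref{eqdim}), we have
$$T_{q/p}(F^*\cN_1)^\vee\simeq T_{q/p}(F^*\cN_1)\otimes\cO_{X_1}\bigl((q-p)(K+(N+1)H)\bigr).$$
Hence the graded sheaf is $\cV_q$.
\end{proof}

\begin{lm}\label{lmNak}
Let $Y$ be a projective scheme over a noetherian local ring, and let $a_1,\ldots,a_e$ be elements of the maximal ideal. Let $\cT_0,\ldots,\cT_e$ be the homology sheaves of the Koszul complex $\mathcal C$ of $\cO_Y$ on these elements. Let $\cV$ be a vector bundle on $Y$. If $H^j(Y,\cV\otimes\cT_l)=0$ for all $j\geq i$ and all $l$, then $H^j(Y,\cV)=0$ for all $j\geq i$.
\end{lm}

\begin{proof}
The hypercohomology $H^j(Y,\cV\otimes\mathcal C)$ is filtered by subquotients of the groups $H^{j+l}(Y,\cV\otimes\cT_l)$, so it vanishes for $j\geq i$. If $j$ is the largest integer with $H^j(Y,\cV)\neq0$, then this hypercohomology is the quotient of $H^j(Y,\cV)$ by $(a_1,\ldots,a_e)$, which is non-zero by Nakayama's lemma. Hence $j<i$.
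\end{proof}

In the following theorem, $(R,X)$ need not be standard.

\begin{thm}\label{thmvan}
Let $H$ be a very ample line bundle on $X$, and suppose that the closed fibers of $X$ have dimension at most $n$.

{\rm 1.} The line bundle $B=K+(d+1)H$ is nef.

{\rm 2.} Let $1\leq i\leq n$, and let $L$ be a line bundle such that $L-(n-i)B$ is ample. Then $H^j(X,K+L)=0$ for every $j\geq i$.
\end{thm}

\begin{proof}
By Lemma \ref{lmred}, we may assume that $(R,X)$ is standard. Then 1 is Corollary \ref{cornef}.2.

We prove 2, with the notation of Lemma \ref{lmthick}. Let $\cT_0,\ldots,\cT_\nu$ be the Koszul homology sheaves of $\cO_{X_1}$ on $t_1,\ldots,t_\nu$. They are coherent sheaves on $Z$. By 1, the line bundle $L-eB$ is ample for $0\leq e\leq n-i$. By Serre vanishing, there is a power $q>1$ of $p$ such that the finitely many sheaves
$$\mathcal W\otimes\cT_l\otimes\cO(q(L-eB)),\qquad 0\leq l\leq\nu,\quad 0\leq e\leq n-i,$$
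are $0$-regular with respect to $H$ in the sense of Castelnuovo and Mumford. Their twists by $aH$ with $a\geq0$ then have no higher cohomology.

Put $\mathcal F_l=\mathcal W\otimes\cT_l\otimes\cO(qL)$. For $j\geq i$, $e\geq0$ and $a\geq0$, we have
$$H^{j+e}(Z,\mathcal F_l(aH-eqB))=0.$$
Indeed, this follows from the choice of $q$ if $e\leq n-i$, and from $j+e>n\geq\dim Z$ otherwise. By Proposition \ref{prfr} and Lemma \ref{lmfr}.2, we obtain
$$H^j(X_1,\cV_q\otimes\cT_l)=H^j(Z,\cM_q\otimes\mathcal F_l)=0\qquad(j\geq i).$$
Lemma \ref{lmNak} gives $H^j(X_1,\cV_q)=0$ for $j\geq i$, and Lemma \ref{lmthick} gives $H^j(X_1,K+L)=0$ for $j\geq i$. If $p=0$ in $R$, then $X_1=X$ and we are done. Otherwise $p$ is a non-zero divisor on $X$, and we conclude by Lemma \ref{lmNak} applied to $X$ and the element $p$.
\end{proof}

\section{Very ampleness}\label{sA}

\subsection{Seshadri constants}\label{ssSes}

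In Sections \ref{ssSes} and \ref{ssquad}, the pair $(R,X)$ is standard.

\begin{df}\label{dfSes}
For an ample line bundle $M$ on $X$, we put
$$\varepsilon(M)=\inf_{x\in C}\frac{M\cdot C}{\mult_xC}.$$
Here $C$ runs through the curves in $X$ and $x$ through the closed points of $C$. If $X$ contains no curve, we put $\varepsilon(M)=\infty$.
\end{df}

We have $\varepsilon(aM)=a\varepsilon(M)$ for $a\geq1$, and adding a nef line bundle does not decrease $\varepsilon$. If $M$ is very ample, then $\varepsilon(M)\geq1$. In particular, $\varepsilon(M)>0$ for every ample $M$.

We need two theorems of Bhatt. For an integral scheme $Y$, let $\cO_Y^+$ be the integral closure of $\cO_Y$ in an algebraic closure of the function field.

\begin{thm}\label{thmBh}
{\rm 1. (\cite[Theorem 1.2]{BhDS})} Let $A$ be a regular noetherian ring and let $Y\to{\rm Spec}\,A$ be proper and surjective. Then $A\to R\Gamma(Y,\cO_Y)$ has a left inverse in the derived category of $A$-modules.

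{\rm 2. (\cite{BhCM}, \cite[Theorem C]{BMP})} Let $Y$ be an integral scheme, proper over an excellent local ring of residue characteristic $p>0$, and let $Y_0$ be its closed fiber. If $D$ is an ample line bundle on $Y$, then $H^i_{Y_0}(Y,\cO_Y^+(-D))=0$ for $i<\dim Y$.
\end{thm}

For smooth varieties of characteristic $p$, the following criterion is due to Musta\c t\u a and Schwede \cite{MS}. Its analogue for global generation in mixed characteristic is proved in \cite{BMP}, and we adapt that argument.

\begin{pr}\label{prSes}
If $M$ is ample and $\varepsilon(M)>2d$, then $K+M$ is very ample.
\end{pr}

\begin{proof}
If $Z$ is finite, then $X$ is finite over $R$ and every line bundle is very ample. So we assume $\dim Z\geq1$, and we may replace $d$ by $\dim X$. It suffices to show that
\begin{equation}\label{eqsep}
H^0(X,K+M)\to H^0\bigl(X,\cO_X(K+M)\otimes\cO_X/\mathfrak a\bigr)
\end{equation}
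is surjective for $\mathfrak a=\mathfrak m_x^2$ and for $\mathfrak a=\mathfrak m_x\mathfrak m_y$, where $x\neq y$ are closed points. Indeed, $K+M$ then defines a morphism to a projective space over $R$ that is a closed immersion on $Z$. By properness and Nakayama's lemma, it is a closed immersion on $X$.

Let $\Sigma$ be $\{x\}$ in the first case and $\{x,y\}$ in the second. Let $\mu\colon Y\to X$ be the blow-up of $\Sigma$, with exceptional divisor $E$ and closed fiber $Y_0$. We write $M$ also for $\mu^*M$. Put $G=(d+1)E$ in the first case and $G=dE$ in the second. The class $M-sE$ is ample for small $s>0$, and it is nef for $0\leq s\leq\varepsilon(M)/\#\Sigma$ by Definition \ref{dfSes}. Since $\varepsilon(M)>2d\geq d+1$, the line bundle $M-G$ is ample. Since $K_Y=\mu^*K+(d-1)E$, we also have
\begin{equation}\label{eqtr}
\mu_*\cO_Y(K_Y-G)=\mathfrak a\cdot\cO_X(K).
\end{equation}

Define a sheaf $Q$, supported on $E$, by the exact sequence
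$$0\to\cO_Y^+(-M)\to\cO_Y^+(G-M)\to Q\to0.$$
We have a commutative diagram, in which $\partial$ and $\partial'$ are boundary maps:
$$\begin{CD}
H^d_\Sigma(X,\cO_X(-M))@>{\alpha}>>H^d_E(Y,\cO_Y^+(-M))@<{\partial}<<H^{d-1}(Y,Q)\\
@V{\gamma}VV@VVV@|\\
H^d_Z(X,\cO_X(-M))@>>>H^d_{Y_0}(Y,\cO_Y^+(-M))@<{\partial'}<<H^{d-1}(Y,Q).
\end{CD}$$
The sheaf $\cO_Y^+$ is the filtered colimit of the structure sheaves of finite covers of $Y$. Hence $\alpha$ is injective by Theorem \ref{thmBh}.1, applied to the local rings of $X$ at $\Sigma$. The map $\partial'$ is injective by Theorem \ref{thmBh}.2, applied to $M-G$.

By local duality and Grothendieck duality, $\gamma$ is the Matlis dual of the map from $H^0(X,K+M)$ to the sum of the completed stalks of $\cO_X(K+M)$ at $\Sigma$. So (\ref{eqsep}) is surjective if $\gamma$ is injective on the submodule annihilated by $\mathfrak a$. Let $\eta$ be an element of this submodule with $\gamma(\eta)=0$. By duality for $\mu$, the map
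$$H^d_\Sigma(X,\cO_X(-M))\to H^d_E(Y,\cO_Y(G-M))$$
is dual to the inclusion of (\ref{eqtr}) in $\cO_X(K)$, twisted by $M$ and completed at $\Sigma$. It therefore kills $\eta$. Hence $\alpha(\eta)$ maps to zero in $H^d_E(Y,\cO_Y^+(G-M))$, and $\alpha(\eta)=\partial\xi$ for some $\xi$. From $\gamma(\eta)=0$ we get $\partial'\xi=0$. Thus $\xi=0$, and so $\eta=0$.
\end{proof}

\subsection{Quadrics}\label{ssquad}

The next lemma is a set-theoretic variant, over the base $R$, of Mumford's results on quadratic equations \cite{Mu}.

\begin{lm}\label{lmquad}
Let $H$ be a very ample line bundle on $X$, and put $\Gamma_a=H^0(X,aH)$. Let $l\geq2$ be an integer such that $H^i(X,(l-1-i)H)=0$ for all $i\geq1$. Then the image of the closed immersion $Z\to\mathbf P(\Gamma_l\otimes_Rk)$ is, as a set, an intersection of quadrics.
\end{lm}

\begin{proof}
Embed $X$ in $\mathbf P^N_R$ by $H$, and let $V=H^0(\mathbf P^N_R,\cO(1))$. A closed point of $\mathbf P(\Gamma_l\otimes_Rk)$ is given by a non-zero $R$-linear map $\lambda\colon\Gamma_l\to k$. Consider the quadratic equations
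\begin{equation}\label{eqminor}
\lambda(vf)\lambda(v'f')=\lambda(vf')\lambda(v'f)\qquad(v,v'\in V,\ f,f'\in\Gamma_{l-1}).
\end{equation}
They hold if $\lambda$ is the evaluation at a point of $Z$. Conversely, suppose that $\lambda$ satisfies (\ref{eqminor}). Then the bilinear form $\lambda(vf)$ has rank at most $1$. Hence there is a direct summand $U\subset V$ of rank $N$ with $\lambda(U\cdot\Gamma_{l-1})=0$. Let $S\subset\mathbf P^N_R$ be the section over ${\rm Spec}\,R$ defined by $U$. We claim that restriction gives an isomorphism
\begin{equation}\label{eqres}
\Gamma_l/(U\cdot\Gamma_{l-1})\to H^0(X\cap S,lH).
\end{equation}

Let $\mathcal C$ be the Koszul complex on $X$ with $\bigwedge^jU\otimes_R\cO_X((l-j)H)$ in degree $-j$. Its homology sheaves are coherent sheaves on the affine scheme $X\cap S$, so they have no higher cohomology. Therefore $H^0(X,\mathcal C)=H^0(X\cap S,lH)$. In the spectral sequence
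$$E_1^{-j,i}={\textstyle\bigwedge^j}U\otimes_RH^i(X,(l-j)H)\Longrightarrow H^{i-j}(X,\mathcal C),$$
the source of (\ref{eqres}) is $E_2^{0,0}$, and (\ref{eqres}) is the edge map. For $j\geq2$, the differential arriving at $E_j^{0,0}$ starts from $E_j^{-j,j-1}$, which is zero by the hypothesis. Hence (\ref{eqres}) is injective. It is surjective because $X\cap S$ is a closed subscheme of $S\simeq{\rm Spec}\,R$: the target is generated by $v^l$, for any $v\in V$ generating $V/U$. This proves the claim.

Thus $\lambda$ factors through $H^0(X\cap S,lH)\otimes_Rk$. As $\lambda\neq0$, the closed point $z$ of $S$ lies in $Z$. This vector space is then the fiber of $lH$ at $z$, and $\lambda$ is the evaluation at $z$ up to a scalar.
\end{proof}

For an integer $s\geq1$, we put
\begin{equation}\label{eqbeta}
\beta(s)=2^{\binom{s(d+1)^2+d}{d}}.
\end{equation}

\begin{pr}\label{prdeg}
Let $H$ be a very ample line bundle on $X$ such that $H-K$ is nef. If $\varepsilon(H)<s$ for an integer $s$, then there is an integral closed subscheme $Y\subset Z$ of positive dimension with
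$$H^{\dim Y}\cdot Y\leq\beta(s).$$
\end{pr}

\begin{proof}
Put $l=(d+1)^2$ and $B=K+(d+1)H$. For $1\leq i\leq d$, the line bundle
$$(l-1-i)H-K-(d-i)B=\bigl(i(d+1)-1\bigr)H+(d-i+1)(H-K)$$
is ample. By Theorem \ref{thmvan} with $n=d$, we have $H^i(X,(l-1-i)H)=0$ for these $i$. The same holds for $i>d$, because $\dim Z\leq d$. By Lemma \ref{lmquad}, the set $Z\subset\mathbf P(H^0(X,lH)\otimes_Rk)$ is an intersection of quadrics.

Choose a curve $C$ and a closed point $x\in C$ with $H\cdot C\leq s\mult_xC$. Let $f\in H^0(X,lH)$ be a section whose germ at $x$ lies in $\mathfrak m_x^{sl+1}\cO_X(lH)$. Its pull-back to the normalization of $C$ vanishes along a divisor of degree $(sl+1)\mult_xC>lH\cdot C$. Hence $f$ vanishes on $C$. So the image of $H^0(X,lH)\to H^0(C,lH)$ has dimension at most
$${\rm length}\ \cO_{X,x}/\mathfrak m_x^{sl+1}\leq r,\qquad\text{where }r=\binom{sl+d}{d}.$$
This means that $C$ lies in a linear subspace $\Pi$ of dimension less than $r$.

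Let $Y$ be an irreducible component of $Z\cap\Pi$ containing $C$, with its reduced structure, and let $j$ be its codimension in $\Pi$. Since $Z\cap\Pi$ is the zero set of a linear system of quadrics on $\Pi$, the subvariety $Y$ is also a component of the intersection of $j$ general members of that system. By B\'ezout's inequality \cite[Example 12.3.1]{Fu}, we have $(lH)^{\dim Y}\cdot Y\leq2^j\leq2^r=\beta(s)$.
\end{proof}

\subsection{Adjoint bundles}\label{ssadj}

With $\beta$ as in (\ref{eqbeta}), we define three integers depending only on $d$:
$$m_0=\beta(7d),\qquad m_1=(d+1)m_0+1,\qquad m_2=m_1+\beta(3dm_0)+1.$$

\begin{thm}\label{thmmain}
Let $R$ be a regular noetherian ring whose residue fields at maximal ideals are perfect of positive characteristic. Let $X$ be a regular projective $R$-scheme of dimension at most $d$.

{\rm 1.} Let $A$ be an ample line bundle on $X$ such that $A-K_X$ is nef. Then $mA$ is very ample for every $m\geq m_0$. For $m\geq d^2m_0$ and $i\geq1$, we have $H^i(X,mA)=0$.

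{\rm 2.} For every ample line bundle $L$ on $X$ and every $m\geq m_1$, the line bundle $K_X+mL$ is ample.

{\rm 3.} For every ample line bundle $L$ on $X$ and every $m\geq m_2$, the line bundle $2K_X+mL$ is very ample.
\end{thm}

In this generality, $2K_X$ cannot be replaced by $K_X$ in 3, by the examples in characteristic $p$ of \cite{GZZ}.

\begin{proof}
By Lemma \ref{lmred}, we may assume that $(R,X)$ is standard.

1. Let $t$ be the least positive integer with $t\varepsilon(A)>2d$. For $m\geq t+1$, the line bundle
$$M=mA-K=(m-1)A+(A-K)$$
is ample and $\varepsilon(M)>2d$. So $mA$ is very ample for all $m\geq t+1$ by Proposition \ref{prSes}.

We show that $t+1\leq m_0$. This is clear if $t=1$, so assume $t\geq2$. The line bundle $H=(t+1)A$ is very ample and $H-K$ is nef. By the minimality of $t$, we have
$$\varepsilon(H)\leq3(t-1)\varepsilon(A)\leq6d<7d.$$
Proposition \ref{prdeg} gives a subvariety $Y\subset Z$ of dimension $e\geq1$ with
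$$(t+1)^e\,(A^e\cdot Y)\leq\beta(7d)=m_0.$$
Since $A^e\cdot Y$ is a positive integer, we obtain $t+1\leq m_0$.

For the vanishing, we apply Theorem \ref{thmvan} to the very ample line bundle $m_0A$, with $n=d$ and $i=1$. The line bundle
$$mA-K-(d-1)\bigl(K+(d+1)m_0A\bigr)=\bigl(m-(d^2-1)m_0-d\bigr)A+d(A-K)$$
is ample for $m\geq d^2m_0$, because $m_0>d$. Hence $mA$ has no higher cohomology.

2. Let $\tau$ be the least positive integer such that $A=K+\tau L$ is ample. By 1, $m_0A$ is very ample. By Theorem \ref{thmvan}.1, the line bundle
$$K+(d+1)m_0A=m_1K+(m_1-1)\tau L$$
is nef. Thus $K+(\tau-\tau/m_1)L$ is nef. If $\tau>m_1$, then $K+(\tau-1)L$ is ample, contradicting the choice of $\tau$. Hence $\tau\leq m_1$.

3. Let $m\geq m_2$ and put $A=K+mL$. It is ample by 2. By 1, the line bundle $H=m_0A$ is very ample, and $H-K$ is nef. Suppose that $\varepsilon(A)\leq2d$. Then $\varepsilon(H)<3dm_0$, and Proposition \ref{prdeg} gives a subvariety $Y\subset Z$ of dimension $e\geq1$ with $H^e\cdot Y\leq\beta(3dm_0)$. On the other hand,
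$$H-(m-m_1)L=(m_0-1)A+(K+m_1L)$$
is ample by 2. Therefore
$$H^e\cdot Y\geq(m-m_1)^e\,(L^e\cdot Y)\geq m-m_1>\beta(3dm_0),$$
a contradiction. Hence $\varepsilon(A)>2d$, and $K+A=2K+mL$ is very ample by Proposition \ref{prSes}.
\end{proof}

We deduce a boundedness statement for regular models.

\begin{cor}\label{corbdd}
Let $n$ and $v$ be positive integers. Consider the regular schemes $X$ that are projective and flat of pure relative dimension $n$ over some discrete valuation ring $R$ of mixed characteristic with perfect residue field.

{\rm 1.} There is a finite set of pairs $(N,P)$, depending only on $n$ and $v$, with the following property. Suppose that $X$ carries an ample line bundle $A$ such that $A-K_X$ is nef and $A^n\leq v$ on the generic fiber. Then, for one of these pairs, $X$ is isomorphic to a closed subscheme of $\mathbf P^N_R$ with Hilbert polynomial $P$. In particular, the special fibers of these schemes form a bounded family over $\mathbf Z$.

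{\rm 2.} The special fibers of those $X$ for which $-K_X$ is ample and the generic fiber is geometrically connected form a bounded family over $\mathbf Z$, depending only on $n$.
\end{cor}

\begin{proof}
1. We apply Theorem \ref{thmmain}.1 with $d=n+1$. Put $m_3=d^2m_0$, and let $\chi(m)$ be the Hilbert polynomial of $A$ on the generic fiber. For $m\geq m_3$, the line bundle $mA$ is very ample and $H^0(X,mA)$ is a free $R$-module of rank $\chi(m)$.

The geometric generic fiber is smooth and has at most $v$ components. The degree of a non-degenerate projective variety exceeds its codimension, so each component $Y$ satisfies $h^0(Y,mA)\leq m^n(A^n\cdot Y)+n$. Hence $0\leq\chi(m)\leq v(m^n+n)$ for $m\geq m_3$. The polynomial $\chi$ has degree $n$, and it is determined by its integer values at $m_3,\ldots,m_3+n$. So there are only finitely many possibilities for $\chi$. The line bundle $m_3A$ embeds $X$ in $\mathbf P^N_R$ with $N=\chi(m_3)-1$ and with Hilbert polynomial $P(a)=\chi(m_3a)$. The corresponding Hilbert schemes are of finite type over $\mathbf Z$, which gives the last assertion.

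2. The generic fiber is a smooth Fano variety of characteristic $0$. By \cite{KMM}, its anticanonical degree is bounded in terms of $n$. We apply 1 to $A=-K_X$.
\end{proof}

\end{document}
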